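\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assu}[thm]{Assumption}

\newcommand{\B}{\mathbb{B}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\mfB}{\mathfrak{B}}
\newcommand{\mfD}{\mathfrak{D}}
\newcommand{\dq}{/\!\!/}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\conj}{\mathrm{conj}}
\newcommand{\FF}{\mathrm{FF}}
\DeclareMathOperator{\dR}{dR}
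\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spa}{Spa}

\begin{document}
\title{The shtuka of a smooth proper rigid analytic variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an integral shtuka to every smooth proper rigid analytic variety over an affinoid perfectoid base of arbitrary characteristic, with no hypothesis on its reduction, and we show that it specializes to de Rham, \'etale and crystalline cohomology. In characteristic $p$ we identify its rational part with the de Rham cohomology defined by motivic tilting. We deduce that the crystalline cohomology of such a variety is overconvergent, and that its Hodge numbers bound the Betti numbers and the Frobenius slopes of the tilted cohomology.
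\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth proper rigid analytic variety $X$ over a perfectoid field $K$ of characteristic $p$ has two $p$-adic cohomologies, whose definitions have nothing in common. The first is crystalline cohomology. It has coefficients in $W(K)$, a ring that ignores the valuation of $K$, and modulo $p$ it gives back the de Rham cohomology of $X$.

The second was introduced by Vezzani \cite{Vez}. One chooses an untilt $K^\sharp$ of characteristic $0$, moves the motive of $X$ to $K^\sharp$ by the motivic tilting equivalence, and takes overconvergent de Rham cohomology there. We call the resulting groups $H^n_{\dR}(X,K^\sharp)$ the \emph{tilted cohomology} of $X$. Vezzani expected them to vary algebraically with the untilt, and this is now known.

\begin{thm*}[Le Bras--Vezzani \cite{LV}]
There is a complex $\dR^{\FF}(X)$ on the Fargues--Fontaine curve of $K$ whose cohomology sheaves are vector bundles, with fibers $H^n_{\dR}(X,K^\sharp)$ at the point given by $K^\sharp$.
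\end{thm*}

This theory has no integral structure, and the differential forms of $X$ play no part in it. Its construction does not show, for instance, that its Betti numbers are bounded by the Hodge numbers of $X$.

The two theories live on the same space $\mcY=\Spa W(\mcO_K)\smallsetminus\{[\varpi]=0\}$, where $\varpi$ is a pseudo-uniformizer. Crystalline cohomology lives on the formal neighborhood of $\{p=0\}$, and tilted cohomology on the complement of this divisor. Following Scholze's picture \cite{Sch18}, one would like them to be two parts of a \emph{shtuka}, that is, a perfect complex on $\mcY$ with a Frobenius that is invertible away from one divisor, the leg. The question makes sense over any perfectoid base $S$, even one with points of both characteristics. The leg meets $\{p=0\}$ exactly over the points of characteristic $p$.

The shtuka is known to exist in two situations. If $X$ has a smooth formal model, it is given by $A_{\inf}$-cohomology or prismatic cohomology \cite{BMS,BS}; see \cite{CK} for semistable models. If the base has characteristic $0$, it is obtained by modifying \'etale cohomology along the leg \cite{BMS,SW}, and its rational part is studied in \cite{Bos,Guo}. The stacks of \cite{ABLRS,ALRS} give a geometric form to this second case, with $p$ inverted both on the variety and in the coefficients. The authors of \cite{ALRS} name as their eventual goal an integral theory that includes rigid spaces of characteristic $p$. For such spaces neither method applies: there is no good model in general, and $p$-adic \'etale cohomology sees only slope zero. We prove the following (see Theorems \ref{main} and \ref{comparison}).

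\begin{thm*}
Let $S=\Spa(R,R^+)$ be an affinoid perfectoid space over $\Z_p$ and let $X\to S$ be smooth and proper. There is a shtuka $\mcE(X)$ over $S$, functorial in $X$ and compatible with base change, with the following properties.
\begin{enumerate}
\item Its restriction to $S$ is $R\Gamma_{\dR}(X/S)$.
\item If $p$ is invertible in $R$, then $(\mcE(X)/p^n)^{\varphi=1}\cong R\Gamma_{\et}(X,\Z/p^n)$.
\item If $p=0$ in $R$, then $\mcE(X)/p^n\cong R\Gamma_{\crys}(X/W_n(R))$.
\item If $p=0$ in $R$ and $S$ is admissible in the sense of \cite{LV}, for example a field, then the restriction of $\mcE(X)$ to $\{p\neq0\}$ is the pullback of $\dR^{\FF}(X)$.
\end{enumerate}
\end{thm*}

The difficulty is to do without good models. Our method is to use bad ones of a controlled kind. We write a smooth affinoid as the zero locus of $c$ equations $f$ in codimension $c$, and take the \emph{derived} zero locus of $f$ over $R^+$. Replacing $f$ by a multiple makes this model worse, but it allows any given map of generic fibers to extend (Proposition \ref{localization}). Modulo $p$, the derived de Rham complex of such a model is correct up to an error killed by a single power of the pseudo-uniformizer (Proposition \ref{bounded}). An error of this kind disappears where $p$ and the equation of the leg are both smaller than that power. This produces the shtuka near the points where the leg meets $\{p=0\}$, and Frobenius spreads it out. We then glue it to the shtuka coming from \'etale cohomology.

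Here are some consequences.
\begin{enumerate}
\item The Betti numbers of tilted cohomology are the crystalline ones. In particular they are at most the de Rham numbers of $X$, and the difference is accounted for by torsion (Corollary \ref{betti}).
\item The Newton polygon of tilted cohomology lies on or above the Hodge polygon of $X$ (Theorem \ref{newton}).
\item For a smooth proper rigid analytic variety over $k(\!(t)\!)$, crystalline cohomology descends to the integral Robba ring, and tilted cohomology is obtained from it by extension of scalars (Theorem \ref{laurent}). For algebraic varieties, overconvergence is a theorem of Kedlaya \cite{Ked00}, proved with de Jong's alterations; see \cite{EV} for algebraic families. A link between tilted cohomology and these coefficients, which are those of Lazda and P\'al \cite{LP}, was envisaged in \cite{Vez}.
\item The inequality of \cite{BMS} between mod $p$ \'etale cohomology in characteristic $0$ and de Rham cohomology in characteristic $p$ holds in analytic families, which need not have a smooth formal model (Corollary \ref{semicont}).
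\end{enumerate}

Two limitations should be kept in mind. We construct the cohomology with constant coefficients, and not a stack or a category of coefficients. Also, properness is meant in the sense of Kiehl (Definition \ref{proper}), which over a field is the usual notion.

Section \ref{secmodels} introduces the models and proves the estimates that we need. Section \ref{secshtuka} constructs the shtuka. Section \ref{seccomp} compares it with tilted cohomology, and Section \ref{secfields} gives the applications over a field.

\section{Complete intersection models}\label{secmodels}

\begin{assu}
We let $S=\Spa(R,R^+)$ be an affinoid perfectoid space over $\Z_p$, not necessarily over a field. We put $A=W(R^{\flat+})$ and let $\xi$ generate the kernel of $A\to R^+$, with $\xi=p$ if $R$ has characteristic $p$. We let $\pi\in A$ be the Teichm\"uller lift of a pseudo-uniformizer of $R^\flat$, chosen so that its image in $R^+$ divides $p$. Thus $(p,\pi)=(\xi,\pi)$. Exponents of $\pi$ lie in $\Z[1/p]$. We fix an integer $d$, and all smooth spaces have relative dimension at most $d$.
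\end{assu}

\emph{Complete} means derived $(p,\pi)$-complete. Derived categories are $\infty$-categories, tensor products of complexes are derived, and $M/a$ is the cone of $a$ on a complex $M$. We write $\bar R$ for the ordinary quotient ring $R^+/pR^+$.

The space $\mcY=\mcY_S=\Spa(A,A)\smallsetminus\{\pi=0\}$ is sousperfectoid and has a Frobenius automorphism $\varphi$. It contains $S=\{\xi=0\}$ and $S^\flat=\{p=0\}$ as Cartier divisors, and each open $S'\subset S$ defines an open $\mcY_{S'}\subset\mcY$ \cite[\S II.1]{FS}. The intersection $Z=S\cap S^\flat$ is the locus of characteristic $p$ of $S$. We use its affinoid neighborhoods
\[
V_m=\{|p|\le|\pi|^m,\ |\xi|\le|\pi|^m\}\subset\mcY,\qquad S_m=V_m\cap S .
\]
Writing $\xi=[a]+pu$ with $u$ a unit, one sees that $V_m$ is the locus $|p|\le|\pi|^m$ in $\mcY_{S_m}$, and that
\begin{equation}\label{nested}
V_{pm}\subset\varphi^{-1}(V_m)\subset V_m .
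\end{equation}
For an affinoid open $V\subset\mcY$ the ring $\mcO^+(V)$ is bounded, hence complete. For a complex $M$ of $A$-modules we put $M_V=M\hot_A\mcO^+(V)$.

\begin{dfn}
Let $\Lambda$ be a complete $A$-algebra. A complete complex $M$ of $\Lambda$-modules is \emph{negligible} [resp.\ \emph{nearly perfect}] if, for some $n$, the endomorphism $\pi^n$ of $M$ is zero [resp.\ factors through a perfect complex]. An \emph{isogeny} is a map with negligible cone.
\end{dfn}

A complex is nearly perfect exactly when a power of $\pi$ kills it in the Verdier quotient by perfect complexes. Hence both classes are thick. They are stable under completed base change. If $M$ is nearly perfect, then $M[1/\pi]$ is perfect, and its formation commutes with completed base change of $M$.

\begin{lemma}\label{nak}
Suppose that $\Lambda$ has no $\pi$-torsion, and let $M$ be a complete complex.
\begin{enumerate}
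\item If $M$ is bounded and $M[1/\pi]$ is zero [resp.\ perfect], then $M$ is negligible [resp.\ nearly perfect].
\item If, for some $n<m$, the endomorphism $\pi^n$ of $M/\pi^m$ is zero [resp.\ factors through a perfect complex], then $M$ is negligible [resp.\ nearly perfect].
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A complete module that is $\pi$-power torsion is killed by one power of $\pi$ \cite{Bh19}. This gives the first case. If $M[1/\pi]$ is perfect, Thomason's extension theorem gives a perfect complex $P$ with $P[1/\pi]\cong(M\oplus M[1])[1/\pi]$. A multiple of this isomorphism by a power of $\pi$ comes from a map $P\to M\oplus M[1]$, which is an isogeny by the first case.

(2) We work in the category of complete complexes [resp.\ in its quotient by perfect complexes]. Put $\varrho=\pi^{m-n}$. In this category $C/\varrho=0$ implies $C=0$. In the second case the reason is as follows. If $C/\varrho$ is perfect over $\Lambda$, then it is perfect over $\Lambda/\varrho$, being a retract of $(C/\varrho)\otimes_\Lambda\Lambda/\varrho$, and so $C$ is perfect by completeness.

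By hypothesis the composite of $\pi^n\colon M\to M$ with $M\to M/\pi^m$ vanishes. Hence $\pi^n=\pi^mh$ for some endomorphism $h$, that is, $\pi^n(1-\varrho h)=0$. The map $1-\varrho h$ is the identity modulo $\varrho$, so it is invertible, and $\pi^n=0$.
\end{proof}

We say that a complete complex $M$, over $A$ or over some $\mcO^+(V_{m_0})$, has a property \emph{near $Z$} if its completed base change $M_{V_m}$ has it for $m\gg0$. By \eqref{nested}, $M$ is negligible near $Z$ if and only if $\varphi^*M$ is.

\begin{cor}\label{nearZ}
\begin{enumerate}
\item If $M/\xi$ is negligible [resp.\ nearly perfect] near $Z$, so is $M$.
\item Let $M$ be a complete complex over $A/\xi$ or over $A/\varphi(\xi)$. If its completed base change to $\bar R$ is negligible, then $M$, seen over $A$, is negligible near $Z$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) An exponent $n$ that works for $(M/\xi)_{V_m}$ works for all larger $m$, so we may take $m>n$. As $\pi^m$ divides $\xi$ in $\mcO^+(V_m)$, the complex $M_{V_m}/\pi^m$ is a retract of $(M/\xi)_{V_m}/\pi^m$. Now apply Lemma \ref{nak}(2).

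(2) The complex $M\hot_A\bar R$ is an extension of the given base change and its shift, so some $\pi^n$ kills it. The map $A\to\mcO^+(V_m)/\pi^m$ factors through $\bar R$, and Lemma \ref{nak}(2) applies for $m>n$.
\end{proof}

We turn to geometry, and refer to \cite[\S IV.4.1]{FS} for smooth spaces over a sousperfectoid base. For a finite set $\Sigma$ of variables $x$ we put $P_\Sigma=R^+\langle x\rangle$, and we let $\B^\Sigma$ be the corresponding unit polydisc over $S$.

\begin{dfn}\label{standard}
A system $f=(f_1,\dots,f_c)$ in $P_\Sigma$ is \emph{transversal} if the $f_j$ and the $c\times c$ minors of their Jacobian matrix generate an ideal containing a power of $\pi$. Its zero locus $U\subset\B^\Sigma$ is then smooth of dimension $|\Sigma|-c$, and the Koszul complex of $f$ on $P_\Sigma[1/\pi]$ resolves $\mcO(U)$. We say that $U$ is a \emph{standard} affinoid, that $\Sigma\to\mcO^+(U)$ is a \emph{presentation} of $U$, and that the animated ring
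\[
P_\Sigma\dq f=P_\Sigma\otimes^L_{\Z[y_1,\dots,y_c]}\Z\qquad(y_j\mapsto f_j,\quad y_j\mapsto0)
\]
is a \emph{model} of $U$.
\end{dfn}

A model may have $\pi$-torsion and higher homotopy groups. This definition and the next three results hold, with the same proofs, over $V_m$ in place of $S$. The first is the implicit function theorem of Tougeron and Elkik \cite{Elk}.

\begin{lemma}\label{implicit}
Let $f$ be transversal. There is an integer $n_0$ with the following property. If $\Lambda$ is a complete $R^+$-algebra without $\pi$-torsion and $f'\equiv f\bmod\pi^{n_0}$ in $\Lambda\langle x\rangle^c$, then $f'=(1+w)\,f(x+v)$ for a vector $v$ and a matrix $w$ with entries in $\pi\Lambda\langle x\rangle$. Consequently:
\begin{enumerate}
\item every model is isomorphic to one defined by polynomials;
\item for $n\ge n_0$ the tube $\{|f|\le|\pi|^n\}\subset\B^\Sigma$ is isomorphic to $U\times\B^c$, by a map $(x+v,f/\pi^n)$ where $v$ is divisible by $\pi$ and vanishes on $U$.
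\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian matrix. The linear map $\lambda(v,w)=Jv+wf$ is surjective after inverting $\pi$, so there is a linear map $\tau$ with $\lambda\tau=\pi^s$. Put $n_0=2s+1$ and $(v,w)=\pi^{s+1}\tau(z)$. Then
\[
(1+w)f(x+v)=f+\pi^{n_0}\bigl(z+\pi Q(z)\bigr),
\]
where $Q$ is an integral restricted power series of order at least $2$. The equation $z+\pi Q(z)=e$ has a unique solution by the contraction principle, and this solution is $0$ for $e=0$. For (1) take $f'$ polynomial, and note that $x\mapsto x+v$ is an automorphism. For (2) take $\Lambda=R^+\langle y\rangle$ and $f'=f-\pi^ny$.
\end{proof}

\begin{lemma}\label{criterion}
Let $U$ be a smooth affinoid with $\Omega^1(U)$ stably free, and let $U\to\B^\Sigma$ be a closed immersion. Adding enough variables to $\Sigma$, all sent to $0$, gives a presentation. Adding finitely many arbitrary elements of $\mcO^+(U)$ to a presentation gives a presentation.
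\end{lemma}

\begin{proof}
The ideal $I\subset P_\Sigma[1/\pi]$ of $U$ is finitely generated, and $I/I^2$ is the kernel of $\mcO(U)^\Sigma\to\Omega^1(U)$ \cite[\S IV.4.1]{FS}. After adding variables it is free, say on $f_1,\dots,f_c\in I$. Choose $g\in1+I$ with $gI\subset(f)$. With one more variable $y$, the equations $f$ and $(1+y)g-1$ define $U\times\{0\}$, and they are transversal once denominators are cleared. For the last claim, lift a new element to $h\in P_\Sigma[1/\pi]$ and add a multiple of the equation $y-h$.
\end{proof}

It follows that the standard opens of a smooth space form a basis. If the space is separated, this basis is stable under intersections.

\begin{prop}\label{localization}
The functor $\mfB\mapsto\mfB[1/\pi]$, from the $\infty$-category $\mathbf M$ of models to the opposite $\mathbf{St}$ of the category of standard affinoids, is a localization. That is, functors on $\mathbf{St}$ with values in any $\infty$-category are equivalent to functors on $\mathbf M$ inverting the maps that become isomorphisms in $\mathbf{St}$.
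\end{prop}

\begin{proof}
Let $\mathbf{St}'$ be the category of objects of $\mathbf{St}$ with a presentation. Let $\mathbf M'$ be the category of models $\mfB$ with a map $\Sigma\to\mfB$ that exhibits $\mfB$ as $P_\Sigma\dq f$ for some transversal $f$. In both cases a morphism includes a compatible map of finite sets. It suffices to show that $\mathbf{St}'\to\mathbf{St}$, $\mathbf M'\to\mathbf M$ and $q\colon\mathbf M'\to\mathbf{St}'$ are localizations.

Fix $U$ and a presentation $\Sigma_0$. For any finite set $\Sigma_1\to\mcO^+(U)$, the category of presentations $\Sigma$ under $\Sigma_1$ is weakly contractible, because of the natural maps
\[
\Sigma\longrightarrow\Sigma\sqcup\Sigma_0\longleftarrow\Sigma_1\sqcup\Sigma_0 .
\]
So the fiber of $\mathbf{St}'\to\mathbf{St}$ over $U$ is weakly contractible, and it is cofinal in the comma category. On functors that invert the maps in the fibers, left Kan extension therefore exists and is inverse to restriction. The same argument applies to $\mathbf M'\to\mathbf M$, since $P_\Sigma\to\pi_0\mfB$ is surjective and so variables can be added without changing $\mfB$.

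Finally, given a presentation $\sigma$ of $U$ with equations $f$, let $L\sigma$ be the pro-object $(P_\Sigma\dq\pi^nf)_n$. A map of $P_\Sigma$-algebras $P_\Sigma\dq\pi^nf\to\mfD$ is a path from $\pi^nf$ to $0$ in $\mfD^c$. Hence a map $L\sigma\to\mfD$ is a path from $f$ to $0$ in $\mfD[1/\pi]^c$. If $\mfD[1/\pi]$ is discrete, this gives
\begin{equation}\label{proadj}
\Map_{P_\Sigma}(L\sigma,\mfD)\cong\Hom_{P_\Sigma}(\mcO(U),\mfD[1/\pi]),
\end{equation}
which is a point or empty. Thus $L$ is a pro-left adjoint of $q$ with $qL=\mathrm{id}$. If a functor $F$ inverts the maps in the fibers of $q$, then $FL$ takes values in constant pro-objects and the counit gives $FLq\cong F$. So $F\mapsto FL$ is inverse to restriction along $q$.
\end{proof}

The next estimate is the reason for using complete intersections. We write $\dR$ for the derived de Rham complex, with no Hodge completion. It has a Hodge filtration $\Fil^\bullet$ and, in characteristic $p$, a conjugate filtration $\Fil_\bullet^{\conj}$ \cite{Bh12}.

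\begin{prop}\label{bounded}
Let $\mfB$ be a model and put $D=\dR_{(\mfB\otimes\bar R)/\bar R}$. The completions of $\Fil^{d+1}D$ and of $D/\Fil_d^{\conj}D$ are negligible. The completion of $D$ is that of a bounded complex of free $\bar R$-modules.
\end{prop}

\begin{proof}
By Lemma \ref{implicit} we may suppose that the equations $f$ are polynomials. Without changing the completions, we replace $\mfB\otimes\bar R$ by $P\dq f$ with $P=\bar R[x]$. Put $P'=\bar R[x^p]$. Both filtrations are linear over the Frobenius twist $P'\dq f^p$, so the $f_j^p$ kill our two complexes. We claim that, for each $c\times c$ minor $g$, a power of $g^p$ kills them too, as complexes of $P'$-modules.

This suffices. By approximating the coefficients in the relation that expresses transversality, we find that the ideal of $R^+[x]$ generated by $f$ and the minors contains an element $\pi^s(1+\pi h)$. So a power of $\pi^{ps}(1+\pi^ph^p)$ kills the two complexes, and the second factor is invertible on their completions.

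Step 1. We compute $D$ by the K\"unneth formula, as in \cite{Bh12}. With $Q=\bar R[y_1,\dots,y_c]$ and $y_j\mapsto f_j$, we have $D=\Omega_P^\bullet\otimes^L_{\Omega^\bullet_Q}\bar R$. By Cartier, $\Omega_Q^\bullet$ is quasi-isomorphic to its subalgebra $\bar R[y^p]\otimes\bigwedge(\omega_1,\dots,\omega_c)$, where $\omega_j=y_j^{p-1}dy_j$. Let $\Gamma$ be the graded dual of $\bar R[u_1,\dots,u_c]$, placed in degree $0$. Over this subalgebra, $\bar R$ has the semi-free resolution $\Kos(y^p)\otimes\bigwedge(\omega)\otimes\Gamma$, with differential $\sum\omega_ju_j$ on the last two factors. Therefore $D\cong C\otimes_{\bar R[u]}\Gamma$, where
\[
C=\Bigl(\Omega_P^\bullet[u],\ d+\sum_ju_jf_j^{p-1}df_j\wedge\Bigr)\otimes_{P'}\Kos(f^p)
\]
is a bounded complex of finite free $P'[u]$-modules. This proves the last assertion.

Step 2. Each $u_j$ is null-homotopic on $C[1/g^p]$. Indeed, $P[1/g]$ is \'etale over $Q[x']$, where $x'$ denotes the variables not involved in the minor. The relative Frobenius of an \'etale map is invertible, so $C[1/g^p]$ is a base change of $C_Q\otimes\Omega^\bullet_{\bar R[x']}$, where $C_Q$ is the analogous complex for $P=Q$ and $f=y$. For $c=1$ the differential of $C_Q$ modulo $y^p$ sends $1$ to $uy^{p-1}dy$, and $y^i$ to $iy^{i-1}dy$ for $0<i<p$. Taking tensor products, we get $C_Q\cong\bar R[-c]$ with $u=0$ on it.

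Step 3. Since $C$ is perfect, some power $g'$ of $g^p$ makes all the $g'u_j$ null-homotopic on $C$. Then $g'$ factors through $C/u_1$, and by induction $g'^c$ factors through $C\otimes\Kos(u)$. Now $\Kos(u)\otimes_{\bar R[u]}\Gamma$ is a shift of $\bar R$. So the endomorphism $g'^c$ of $D$ factors through a perfect complex of $P'$-modules.

The complexes $D/\Fil^{d+1}D$ and $\Fil_d^{\conj}D$ are perfect over $P'$, as one sees on their graded pieces. Hence, if $M$ is either of our two complexes, a power of $g^p$ on $M$ factors through a map $F\to M$ with $F$ perfect. The ring $(P\dq f)[1/g]$ is smooth of dimension at most $d$, so $M[1/g^p]=0$. By compactness of $F$, a further power of $g^p$ kills $F\to M$. This proves the claim.
\end{proof}

We close with the finiteness of coherent cohomology. For a closed subspace $U$ of a unit polydisc, we let $U(\eps)$ be the locus where all coordinates satisfy $|x|\le|\pi|^\eps$.

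\begin{dfn}\label{proper}
A smooth space $X\to S$ is \emph{proper} if it is separated and has a finite cover by affinoid opens $X_i$, each with a closed immersion in a unit polydisc, such that the $X_i(\bar\eps)$ still cover $X$ for some $0<\bar\eps\le1$.
\end{dfn}

This is Kiehl's definition \cite{Kie}. It is stable under base change, it holds for analytifications of smooth projective $R$-schemes, and over a field it agrees with the other usual definitions \cite{Tem}.

\begin{rmk}\label{cover}
We can choose the cover so that all intersections $X_I$ have compatible presentations $\Sigma_I$, with $\Sigma_I\subset\Sigma_J$ for $I\subset J$ and $X_I(\eps)=\bigcap_{i\in I}X_i(\eps)$. Indeed, given a point of $X_i(\bar\eps)$, pick $g\in\mcO(X_i)$ that does not vanish there and such that $\Omega^1(X_i)[1/g]$ is free. The open $U=\{|\pi^s|\le|g|\}$ has the extra coordinate $\pi^s/g$, and $U(\bar\eps)$ contains the point for $s\gg0$. By quasi-compactness we may thus suppose that each $\Omega^1(X_i)$ is free. Then take for $\Sigma_I$ the coordinates of the $X_i$ with $i\in I$, together with one large set of variables sent to $0$ (Lemma \ref{criterion}).
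\end{rmk}

\begin{rmk}\label{ghost}
Consider $\ell$ composable maps between filtered objects with $\ell$ graded pieces in a stable category. If each map vanishes on each graded piece, then the composite vanishes on the underlying objects. This follows by induction on $\ell$.
\end{rmk}

For a standard affinoid $U$, let $\Omega^{j,+}(U)$ be the $\mcO^+(U)$-span of the forms $db_1\wedge\dots\wedge db_j$ with $b_i\in\mcO^+(U)$. It is open and bounded in $\Omega^j(U)$, hence complete, and $\Omega^{\bullet,+}(U)$ is a subcomplex that is functorial in $U$.

\begin{prop}\label{finite}
If $X\to S$ is smooth and proper, then $R\Gamma(X,\Omega^j)$ is a perfect complex of $R$-modules.
\end{prop}

\begin{proof}
This is the argument of Cartan--Serre and Kiehl. Take a cover as in Remark \ref{cover}, with $\ell$ members, and let $C(\eps)$ be the alternating \v Cech complex of $\Omega^{j,+}$ on the $X_i(\eps)$. For $\eps\le\bar\eps$ we have $C(\eps)[1/\pi]=R\Gamma(X,\Omega^j)$, so the restriction maps are isogenies by Lemma \ref{nak}(1).

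Let $\eps<\eps'$, put $x'=x/\pi^\eps$, and let $F\to F'$ be the restriction of $\Omega^{j,+}$ from $X_I(\eps)$ to $X_I(\eps')$. By Lemma \ref{nak}(1) and the Koszul resolution, some $\pi^n$ on $F$ factors through a perfect complex over $R^+\langle x'\rangle$. For each $m$, the module $F'/\pi^m$ is killed by a power $x'^a$ of each variable, and $R^+\langle x'\rangle/(x'^a)$ is finite free over $R^+$. So $\pi^n$ times the map $F/\pi^m\to F'/\pi^m$ factors through a perfect complex over $R^+$.

Write $C(0)\to C(\bar\eps)$ as a composite of $\ell$ restrictions, and apply Remark \ref{ghost} modulo perfect complexes. As this composite is an isogeny, we find that one power of $\pi$, independent of $m$, factors through a perfect complex on $C(0)/\pi^m$. By Lemma \ref{nak}(2), $C(0)$ is nearly perfect.
\end{proof}

\section{The shtuka}\label{secshtuka}

Perfect complexes on affinoid opens of $\mcY$ satisfy descent \cite{And}, so the following notion is local on $S$.

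\begin{dfn}
A \emph{shtuka} over $S$ is a perfect complex $\mcE$ on $\mcY$ with a map $\varphi^*\mcE\to\mcE$ that is invertible away from $\varphi^{-1}(S)=\{\varphi(\xi)=0\}$.
\end{dfn}

If $R$ has characteristic $p$, we define $R\Gamma_{\crys}(X/W_n(R))$ by gluing, over the standard opens $U$, the derived crystalline cohomology of the abstract $R$-algebras $\mcO(U)$. When $R$ is a field these algebras are regular, and this is the hypercohomology of the de Rham--Witt complex $W_n\Omega_X^\bullet$.

\begin{thm}\label{main}
There is a contravariant functor $X\mapsto\mcE(X)$ from smooth proper spaces over $S$ to shtukas over $S$. It commutes with base change, and there are natural isomorphisms:
\begin{enumerate}
\item $\mcE(X)|_S\cong R\Gamma_{\dR}(X/S)$;
\item $(\mcE(X)/p^n)^{\varphi=1}\cong R\Gamma_{\et}(X,\Z/p^n)$, if $p$ is invertible in $R$;
\item $\mcE(X)/p^n\cong R\Gamma_{\crys}(X/W_n(R))$, compatibly with Frobenius, if $p=0$ in $R$.
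\end{enumerate}
\end{thm}

We first name the structure carried by prismatic cohomology.

\begin{dfn}
A \emph{gauge} $M$ consists of a complete complex $\Delta$ of $A$-modules, a decreasing filtration $N^\bullet$ of $E=\varphi^*\Delta$ by complete complexes, and a filtered map $(N^i\to\xi^iA\otimes_A\Delta)_{i\ge0}$. The filtration and the map are linear over the $\xi$-adically filtered ring $A$, and $N^i=E$ for $i\le0$. We use the following notation.
\begin{itemize}
\item $\varphi_i\colon N^i\to\Delta$ is the given map divided by $\xi^i$. The \emph{Frobenius} of $E$ is $\varphi^*\varphi_0\colon\varphi^*E\to E$.
\item $\Fil^i=N^i/\xi N^{i-1}$ is a filtration of $E/\xi$, with graded pieces $\Hdg^i$.
\item $\gr^i=N^i/N^{i+1}$ is an iterated extension of $\Hdg^0,\dots,\Hdg^i$, and $\varphi_i$ maps it to $\Delta/\xi$.
\item The \emph{perfection} $\Pi$ is the completed colimit of $E\to\Delta\to(\varphi^{-1})^*\Delta\to\cdots$, along $\varphi_0$ and its twists. Thus $\varphi^*\Pi\cong\Pi$.
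\end{itemize}
\end{dfn}

The factorization of $\xi\colon N^d\to N^d$ through $N^{d+1}$ gives a triangle
\begin{equation}\label{triangle}
\Fil^{d+1}\longrightarrow N^d/\xi\longrightarrow\gr^d .
\end{equation}

Let $\mfB$ be a complete animated $R^+$-algebra. The completion of its derived prismatic cohomology relative to $A$, with the Nygaard filtration, is a gauge $M(\mfB)$, whose formation commutes with base change in $S$. We use the following results.
\begin{itemize}
\item[(P1)] The filtered complex $E/\xi$ is the completion of $\dR_{\mfB/R^+}$ with its Hodge filtration, and $\gr^i\to\Delta/\xi$ is the $i$-th step of the conjugate filtration (\cite[\S15]{BS}, \cite[\S\S5.1--5.2]{BL}).
\item[(P2)] If $\xi=p$, then $E$ with its Frobenius is the completed derived crystalline cohomology of $\mfB$ over $A$. In particular, if $\mfB=\mfD/p$ for an $A$-algebra $\mfD$, it is the completion of $\dR_{\mfD/A}$ \cite[Theorem 5.2]{BS}.
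\item[(P3)] If $p$ is invertible in $R$ and $\mfB$ is a model of $U$, then $\Pi/\xi$ is almost isomorphic to $R\Gamma_v(U,\mcO^+)$, and $((\Pi/p^n)[1/\pi])^{\varphi=1}\cong R\Gamma_{\et}(U,\Z/p^n)$ \cite[Corollary 8.11, Theorem 9.1, Lemma 9.2]{BS}.
\end{itemize}
In (P3), almost mathematics refers to the ideal $(\pi^{1/p^\infty})$. The perfection depends only on $\pi_0\mfB$, since Frobenius kills the higher homotopy groups of an animated $\F_p$-algebra. The cited result identifies $\Pi/\xi$ with arc cohomology, which almost agrees with $R\Gamma_v(U,\mcO^+)$ by descent to perfectoid rings.

By a \emph{generic test space} we mean an affinoid perfectoid $S'=\Spa(R',R'^+)$ over $S$ on which $p$ is invertible. We put $\overline\Pi_{S'}=\Pi\otimes_AR'^+/\pi$.

\begin{dfn}
Let $\mathbf C$ be the stable subcategory of gauges generated by the $M(\mfB)$, for $\mfB$ a model. Let $\mathbf N\subset\mathbf C$ consist of the gauges such that $\Hdg^j[1/\pi]=0$ for all $j$, and $\overline\Pi_{S'}$ is almost zero for all generic test spaces. We put $\mathbf Q=\mathbf C/\mathbf N$.
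\end{dfn}

For a model, $\Hdg^j[j]$ is the $j$-th exterior power of the two-term complex given by the Jacobian matrix. So $\Hdg^j$ is bounded for every gauge in $\mathbf C$, and Lemma \ref{nak}(1) applies to it.

\begin{prop}\label{MX}
There is a contravariant functor $X\mapsto M(X)$ from quasi-compact separated smooth spaces to $\mathbf Q$ that satisfies descent for finite standard covers, with natural isomorphisms $M(U)\cong M(\mfB)$ for $\mfB$ a model of $U$. It commutes with base change, and for $M(X)$ we have naturally
\[
\Hdg^j[1/\pi]\cong R\Gamma(X,\Omega^j)[-j],\qquad\bigl((E/\xi)/\Fil^{d+1}\bigr)[1/\pi]\cong R\Gamma_{\dR}(X/S),
\]
while $\overline\Pi_{S'}$ is almost isomorphic to $R\Gamma_v(X_{S'},\mcO^+/\pi)$.
\end{prop}

\begin{proof}
The three formulas hold for a model of $U$, naturally in the model, by (P1) and (P3). By the definition of $\mathbf N$, the first and third invariants detect isomorphisms in $\mathbf Q$. Proposition \ref{localization} therefore turns $M$ into a functor on standard affinoids, and it turns the formulas into natural isomorphisms of such functors. The same two invariants show that $M$ takes a finite standard cover to a finite limit diagram. Standard opens form a basis stable under intersections, so the limit $M(X)=\varprojlim_{U\to X}M(U)$ exists and equals the finite limit $\varprojlim_IM(X_I)$ for any finite standard cover. Base change preserves models and $\mathbf N$, so it commutes with $M$.
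\end{proof}

We call a complex over $R'^+/\pi$ \emph{almost perfect} if every $\pi^\eps$ with $\eps>0$ factors on it through a perfect complex. This is a thick condition, satisfied by almost zero complexes.

\begin{rmk}\label{almost}
If $\overline\Pi_{S'}$ is almost zero [resp.\ almost perfect], then $\Pi_V$ is negligible [resp.\ nearly perfect] for every affinoid open $V\subset\mcY_{S'}$. Indeed, $\pi$ divides some $p^a$ in $\mcO^+(V)$. So $\Pi_V/\pi$ is a retract of $(\Pi_V/\pi)/p^a$, which is an iterated extension of base changes of $\overline\Pi_{S'}$. Now apply Lemma \ref{nak}(2) with $n=1/p$ and $m=1$.
\end{rmk}

\begin{dfn}\label{deffinite}
A gauge in $\mathbf C$ is \emph{finite} if
\begin{itemize}
\item[(a)] each $\Hdg^j$ is nearly perfect over $R^+$,
\end{itemize}
and if, for every generic test space $S'$,
\begin{itemize}
\item[(b)] the complex $\overline\Pi_{S'}$ is almost perfect;
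\item[(c)] the map $\gr^d\to\Pi/\xi$ becomes invertible after applying $(-\hot_{R^+}R'^+)[1/\pi]$.
\end{itemize}
\end{dfn}

Finite gauges form a thick subcategory containing $\mathbf N$, so finiteness is a property of objects of $\mathbf Q$. Theorem \ref{main} will follow from the next two propositions.

\begin{prop}\label{isfinite}
If $X$ is proper, then $M(X)$ is finite.
\end{prop}

\begin{proof}
Condition (a) follows from Proposition \ref{finite} and Lemma \ref{nak}(1).

For (b), let $h\colon X_{S'}\to S'$ be the projection. By the relative primitive comparison theorem \cite[Corollary 3.9.24, Theorem 3.10.17]{Man}, the sheaves $R^ih_*\F_p$ are local systems that vanish for large $i$, and $Rh_*\F_p\otimes\mcO^+/\pi\to Rh_*\mcO^+/\pi$ is an almost isomorphism. By almost purity, the groups $H^i(X_{S'},\mcO^+/\pi)$ are then almost finite projective over $R'^+/\pi$, and almost zero for large $i$. This gives (b).

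By (a) and (b), the map in (c) is a map of perfect complexes that commutes with base change. So we may suppose that $S'=S=\Spa(C,\mcO_C)$, with $C$ algebraically closed of characteristic $0$. We prove (c) for every standard affinoid $U$. On cohomology the map is a natural $\mcO(U)$-linear map $\Omega^i(U)\to H^i_v(U,\mcO)$. Both sides are the sections of vector bundles compatible with \'etale pullback \cite[Proposition 3.23]{Sch13}, so it suffices to treat a polydisc with its smooth model. There $\gr^d=\Delta/\xi$ and $\Fil^{d+1}=0$. By \eqref{triangle} $\varphi_d$ is invertible, so $\varphi_0$ has an inverse up to $\xi^d$. Hence $\Delta\to(\varphi^{-n})^*\Delta$ has an inverse up to $(\varphi^{-1}(\xi)\cdots\varphi^{-n}(\xi))^d$. The image of this element in $\mcO_C$ has $p$-adic valuation $d(p^{-1}+\dots+p^{-n})\le d$. So the cohomology of the cone of $\Delta/\xi\to\Pi/\xi$ is killed by $p^{2d}$.
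\end{proof}

\begin{prop}\label{functor}
There is an exact functor $M\mapsto\mcE$ from finite gauges to shtukas that vanishes on $\mathbf N$ and commutes with base change. We have $\mcE|_S\cong((E/\xi)/\Fil^{d+1})[1/\pi]$. The shtuka $\mcE$ is given by $E$ on $V_m$ for $m\gg0$, and by $\Pi$ in a neighborhood of $S^\flat\smallsetminus Z$.
\end{prop}

\begin{proof}
Let $S_\eta=S\smallsetminus Z$. We construct $\mcE$ over $S_m$ and over $S_\eta$, and then glue.

Step 1. We claim that $\Fil^{d+1}$ and the cone $C_d$ of $\gr^d\to\Delta/\xi$ are negligible near $Z$, for every gauge in $\mathbf C$. It suffices to treat the gauge of a model. For $\Fil^{d+1}$ the claim follows from Proposition \ref{bounded} and Corollary \ref{nearZ}(2). The same results apply to $\varphi^*C_d$, whose base change from $A/\varphi(\xi)$ to $\bar R$ is the completion of $D/\Fil_d^{\conj}D$. To check this identification, note that for polynomial algebras both conjugate filtrations are the canonical truncations of complexes with completely flat cohomology, and that both are left Kan extended from there. This proves the claim.

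By \eqref{triangle} and Corollary \ref{nearZ}(1), $\varphi_d\colon N^d\to\Delta$ is an isogeny near $Z$. The cone of $N^d\to E$ is killed by $\xi^d$, and $\varphi_0$ restricts to $\xi^d\varphi_d$ on $N^d$. So, for $m\gg0$, a power of $\pi\xi$ kills the cone of $\varphi_0$ on $V_m$, and a power of $\pi\varphi(\xi)$ kills the cone of $\varphi^*E\to E$ on $\varphi^{-1}(V_m)$.

Now let $M$ be finite. By (a) and the claim, $E/\xi$ is nearly perfect near $Z$, and so is $E$ by Corollary \ref{nearZ}(1). For $m\gg0$ we get a perfect complex $E_{V_m}[1/\pi]$ on $V_m$, with a Frobenius that is invertible away from $\varphi^{-1}(S)$. By Lemma \ref{spread} below, it defines a shtuka over $S_m$. If $M$ lies in $\mathbf N$, the same reasoning shows that this shtuka is zero for $m\gg0$.

Step 2. Let $\Xi$ be the pushout of $E\leftarrow N^d\to\Pi$, where the second map is induced by $\varphi_d$. The canonical map $E\to\Pi$ and the map $\xi^d\colon\Pi\to\Pi$ define $\beta\colon\Xi\to\Pi$. The cone of $\Pi\to\Xi$ is $E/N^d$, which is nearly perfect and killed by $\xi^d$. By Remark \ref{almost}, $\Pi$ and $\Xi$ thus define perfect complexes on $\mcY_{S_\eta}$, and $\beta$ is invertible away from $S_\eta$. Both complexes are zero if $M$ lies in $\mathbf N$.

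The divisors $\varphi^n(S_\eta)$, $n\in\Z$, are disjoint from each other and from $S^\flat$, and those with $n\ge0$ form a locally finite family in $\mcY_{S_\eta}$. Put $W=\mcY_{S_\eta}\smallsetminus\bigcup_{n\ge1}\varphi^n(S_\eta)$. On $\varphi^{-1}(W)=W\smallsetminus S_\eta$ we have the map
\[
\varphi^*\Xi\xrightarrow{\varphi^*\beta}\varphi^*\Pi\cong\Pi\xrightarrow{\beta^{-1}}\Xi ,
\]
which is invertible away from $\varphi^{-1}(S_\eta)$. By Lemma \ref{spread}, $\Xi|_W$ defines a shtuka over $S_\eta$.

Step 3. The map $E\to\Xi$ commutes with Frobenius. We show that it is invertible on $W\cap V_m$. Let $T$ be the support of its cone, a closed subset of $W\cap V_m$.

By \eqref{triangle}, modulo $\xi$ the map factors as
\begin{equation}\label{modxi}
E/\xi\longrightarrow(E/\xi)/\Fil^{d+1}\longrightarrow\Xi/\xi ,
\end{equation}
where the second arrow has the same cone as $\gr^d\to\Pi/\xi$. The first arrow is invertible on $S_m$ by Step 1, and the second is invertible on $S_\eta$ by (c). So $T$ does not meet $S$.

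Let $\Spa(C^\flat,\mcO_{C^\flat})$ be a geometric point of $S^\flat\cap W\cap V_m$. There our map is
\[
(E\hot_A\mcO_{C^\flat})[1/\pi]\longrightarrow(\Pi\hot_A\mcO_{C^\flat})[1/\pi].
\]
It is invertible on Frobenius invariants, because these are unchanged by completed perfection \cite[Lemma 9.2]{BS}. Both sides are perfect complexes over $C^\flat$ with bijective Frobenius, so the map is invertible by Lang's theorem. So $T$ does not meet $S^\flat$.

Since $T$ avoids $S$, the Frobenius shows that $\varphi^{-1}(T)\subset T$. Suppose that $y\in T$, and choose an affinoid open $S'\subset S_m\cap S_\eta$ with $y\in\mcY_{S'}$. As $T$ is closed and avoids $S^\flat$, it avoids $\{|p|\le|\pi|^{m'}\}\subset\mcY_{S'}$ for some $m'$, by quasi-compactness. But this set contains $\varphi^{-n}(y)$ for large $n$. Hence $T$ is empty.

The two shtukas therefore glue over $S=S_m\cup S_\eta$. Increasing $m$ does not change the result, so we obtain a functor. The two arrows of \eqref{modxi} glue to the formula for $\mcE|_S$. Every step commutes with base change.
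\end{proof}

We used the following form of continuation by Frobenius (compare \cite[Lecture 12]{SW}). It applies equally over an open subset of $S$.

\begin{lemma}\label{spread}
Let $W\subset\mcY$ be an open subset that contains $S$ and $S^\flat$, with $\varphi^{-1}(W)\subset W$. Restriction is an equivalence from shtukas to perfect complexes $\mcE$ on $W$ with a map $\varphi^*\mcE\to\mcE$ on $\varphi^{-1}(W)$ that is invertible away from $\varphi^{-1}(S)$.
\end{lemma}

\begin{proof}
The adjoint map $\mcE\to\varphi_*\mcE$ is invertible on $W\smallsetminus S$. The unique extension of the pair to $\varphi(W)$ is obtained by gluing $\mcE$ on $W$ to $\varphi_*\mcE$ on $\varphi(W)\smallsetminus S$ along this map. Now iterate, and note that the $\varphi^n(W)$ exhaust $\mcY$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The functor of Proposition \ref{functor} factors through the finite objects of $\mathbf Q$, and we let $\mcE(X)$ be its value on $M(X)$. It does not depend on the bound $d$: the natural map between the complexes $\Xi$ for $d+1$ and for $d$ is invertible away from $S$, and also on $S$ by \eqref{modxi}. Assertion (1) follows from Propositions \ref{MX} and \ref{functor}.

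For $V=\{|p|\le|\pi|^m\}$ we have $\mcO(V)/p^n=W_n(R^\flat)$, so $A/p^n\to\mcO^+(V)/p^n$ is an isogeny by Lemma \ref{nak}(1). Hence $\mcE(X)/p^n$ is $(\Pi/p^n)[1/\pi]$ if $p$ is invertible in $R$, and $(E/p^n)[1/\pi]$ if $p=0$ in $R$. Assertion (2) now follows from (P3) by descent.

For (3), let $\mfB$ be a model of $U$, and let $E'$ be its derived crystalline cohomology before $\pi$-completion. By base change, $(E'/p^n)[1/\pi]=R\Gamma_{\crys}(\mcO(U)/W_n(R))$. We must show that the natural map from this complex to $(E/p^n)[1/\pi]$ is invertible. We may take $n=1$, so that it comes from the completion map of $\dR_{\mfB/R^+}$. Since $R^+$ is perfect, $R^+[x]\to R^+\langle x\rangle$ is relatively perfect and has zero cotangent complex. Thus $L_{\mfB/R^+}$ is the two-term Jacobian complex, and $\Fil_d^{\conj}$ is already complete. The quotient by $\Fil_d^{\conj}$ vanishes once $\pi$ is inverted. Before completion this holds because $\Omega^j(U)=0$ for $j>d$, and after completion it holds by Proposition \ref{bounded}. We conclude by Proposition \ref{localization} and descent.
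\end{proof}

\begin{rmk}
If $X$ has a smooth proper formal model, then $M(X)$ is the gauge of this model and $E$ is perfect over $A$. Steps 1 and 3 then apply with $\mcY$ in place of $V_m$. So $\mcE(X)$ is the restriction to $\mcY$ of the cohomology of \cite{BMS,BS}.
\end{rmk}

\begin{cor}\label{semicont}
Let $s\in S$ be a point of rank one and characteristic $p$. For every geometric point $s'$ of rank one and characteristic $0$ in some neighborhood of $s$, and every $n$,
\[
\dim_{\F_p}H^n_{\et}(X_{s'},\F_p)\le\dim H^n_{\dR}(X_s).
\]
\end{cor}

\begin{proof}
The dimensions of the cohomology groups of the fibers of the perfect complex $\mcE(X)/p$ are upper semicontinuous on $|S^\flat|=|S|$. By base change, Theorem \ref{main} and Lang's theorem, their values at $s'$ and $s$ are the two sides.
\end{proof}

\section{The comparison with tilted cohomology}\label{seccomp}

\begin{assu}
In this section $S$ has characteristic $p$ and is admissible in the sense of \cite{LV}, as is the case for a perfectoid field. Thus $\xi=p$, $Z=S$ and $\varphi^{-1}(V_m)=V_{pm}$. The bound $d$ is enlarged when needed.
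\end{assu}

We recall the construction of \cite{LV} in the form that we use. Motives are \'etale, with rational coefficients.
\begin{itemize}
\item[(M1)] Restriction to $S$ identifies the colimit of the categories of compact motives over the $V_m$ with the category of compact motives over $S$ (see also \cite{AGV}).
\item[(M2)] Over affinoid opens $V\subset\mcY\smallsetminus S$ there is an exact contravariant de Rham realization, compatible with restriction. It sends a smooth affinoid with a system of strict neighborhoods $T_h$ to $\varinjlim\Omega^\bullet(T_h/V)$, naturally in such systems.
\item[(M3)] Let $X\to S$ be smooth and proper, and extend its motive to a compact motive $\mathsf X$ over some $V_m$. The relative Frobenius of $X$ is invertible on motives, and it extends to $\mathsf X\to\varphi^*\mathsf X$ for larger $m$. The de Rham realization of $\mathsf X$ on $V_m\smallsetminus S$, with this Frobenius, descends to the Fargues--Fontaine curve $(\mcY\smallsetminus S)/\varphi^\Z$. The result is the perfect complex $\dR^{\FF}(X)$.
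\end{itemize}

\begin{thm}\label{comparison}
For $X\to S$ smooth and proper, the pullback of $\dR^{\FF}(X)$ to $\mcY\smallsetminus S$ is naturally isomorphic to the restriction of $\mcE(X)$, compatibly with Frobenius.
\end{thm}

We first treat affinoids that lift. The category of \emph{germs} is the colimit over $m$ of the categories of complete complexes over $\mcO^+(V_m)$ modulo negligible ones. By Step 1 of Proposition \ref{functor}, the complex $E$ of the gauge $M(U)$ has a well-defined germ $E(U)$. A finite diagram of germs is defined over some $V_m$. We can then evaluate it on the affinoid opens $V\subset V_m$, by $(-)_V[1/\pi]$.

\begin{prop}\label{lift}
Let $T$ be a standard affinoid over $V_m$, with fiber $T_0$ over $S$. There is an isomorphism of germs $E(T_0)\cong\Omega^{\bullet,+}(T/V_m)$, natural in $T$ and compatible with increasing $m$ and with $\varphi^*$. The value of the right side on $V$ is $\Omega^\bullet(T_V/V)$.
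\end{prop}

\begin{proof}
The Koszul resolutions show that $\mcO(T)$ has no $p$-torsion and that $\mcO(T)/p=\mcO(T_0)$. A presentation of $T$ induces a presentation $\sigma$ of $T_0$, and \eqref{proadj} gives a natural map $L\sigma\to\mcO^+(T)/p$. For a model $\mfB$ far enough in the tower $L\sigma$, (P2) gives
\[
E(\mfB)\longrightarrow\bigl(\dR_{\mcO^+(T)/A}\bigr)^\wedge\longrightarrow\Omega^{\bullet,+}(T/V_m).
\]
This is a map of germs that is natural in the presentation. It is thus natural in $T$, because forgetting the presentation is a localization.

Let $C$ be the cone of its linearization over $\mcO^+(V_m)$. By Proposition \ref{bounded}, $C/p$ is bounded. Since $R^+\to\mcO^+(V_m)/p$ is an isogeny, the same proposition shows that, modulo $p$ and after inverting $\pi$, our map is the identity of $\Omega^\bullet(T_0)$. So $C/p$ is negligible by Lemma \ref{nak}(1), and $C$ is negligible near $Z$ by Corollary \ref{nearZ}(1).

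The last claim holds because $\Omega^{j,+}(T/V_m)$ is nearly perfect over $\mcO^+(V_m)\langle x\rangle$, and the Koszul resolution is stable under base change.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
The space $X$ need not lift to $V_m$. Following Berthelot's idea, we replace a lift by a diagram of tubes.

Step 1. Take a cover with $\ell$ members and presentations $\Sigma_I$ as in Remark \ref{cover}, with equations $f_I$. Lift these to $\tilde f_I$ over $A$. The lifts are transversal over $V_{m_0}$ for some $m_0$, and we call $\tilde X_I$ their zero loci. Choose $s$ such that $\pi^sf_I\in(f_J)$ for all $I\subset J$, so that $\pi^s\tilde f_I\in(\tilde f_J,p)$. Put $n_I=n+s|I|$, with $n$ so large that Lemma \ref{implicit}(2) applies to every $\tilde f_I$. For $m\ge m_0$ larger than all the $n_I+s+1$, and for $0\le\eps\le\bar\eps$, define the standard affinoids
\[
T_I(\eps)=\{|x|\le|\pi|^\eps,\ |\tilde f_I|\le|\pi|^{n_I+\eps}\}\subset\B^{\Sigma_I}_{V_m}.
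\]
The projections map $T_J(\eps)$ to $T_I(\eps)$ for $I\subset J$. For $\eps>0$, the $T_I(\eps')$ with $\eps'<\eps$ are strict neighborhoods of $T_I(\eps)$. For each $I$ separately, Lemma \ref{implicit}(2) gives isomorphisms
\begin{equation}\label{product}
T_I(\eps)\cong\tilde X_I(\eps)\times\B^{c_I}(\eps),
\end{equation}
compatible with $\eps$, under which $\tilde X_I(\eps)$ is the zero section.

Let $\mathsf X(\eps)$ be the colimit over $I$ of the motives of the $T_I(\eps)$. By \eqref{product}, homotopy invariance and descent, the inclusions $X_I(\eps)\to T_I(\eps)_0$ identify $\mathsf X(\eps)|_S$ with the motive of $X$. Fix $0<\eps_1<\dots<\eps_{\ell+2}\le\bar\eps$. By (M1), we may increase $m$ so that the maps between the $\mathsf X(\eps_i)$ are invertible. We also take $m$ large enough for the finitely many diagrams of germs used below.

Step 2. Let $V\subset V_m\smallsetminus S$ be an affinoid open. Put
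\[
H(\eps)=\varprojlim_I\Omega^\bullet(T_I(\eps)_V/V),\qquad H^\dagger(\eps)=\varinjlim_{\eps'<\eps}H(\eps').
\]
By (M2) and (M3), each $H^\dagger(\eps_i)$ is the complex of sections of $\dR^{\FF}(X)$ on $V$, and the transition maps between them are invertible. Proposition \ref{lift} gives maps, compatible with $i$ and with $V$,
\[
H(\eps_i)\cong\varprojlim_IE(T_I(\eps_i)_0)_V[1/\pi]\longrightarrow\varprojlim_IE(X_I(\eps_i))_V[1/\pi]\cong\mcE(X)(V).
\]
We show that the composite $\gamma\colon H^\dagger(\eps_1)\to H(\eps_1)\to\mcE(X)(V)$ is invertible.

Let $F_i$ be the fiber of $H(\eps_i)\to\mcE(X)(V)$. It is the limit over $I$ of the fibers $F_{i,I}$ of the displayed maps. By Proposition \ref{lift}, applied to the inclusions $\tilde X_I(\eps_i)\to T_I(\eps_i)$, we have
\[
F_{i,I}\cong\ker\bigl(\Omega^\bullet(T_I(\eps_i)_V/V)\to\Omega^\bullet(\tilde X_I(\eps_i)_V/V)\bigr),
\]
compatibly with $i$. In terms of \eqref{product}, these are the forms of positive weight in the coordinates of $\B^{c_I}$. On forms of weight $a$, contraction with the Euler vector field divided by $a$ is a null-homotopy. As $p$ is invertible on $V$, the norm of $1/a$ grows at most polynomially, so this homotopy converges on any smaller polydisc. Hence $F_{i,I}\to F_{i+1,I}$ is zero. Filtering by $|I|$ and using Remark \ref{ghost}, we see that $F_1\to F_{\ell+1}$ is zero.

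Now take fibers over $\mcE(X)(V)$ in the sequence
\[
H^\dagger(\eps_1)\to H(\eps_1)\to H(\eps_{\ell+1})\to H^\dagger(\eps_{\ell+2}).
\]
The composite is invertible, and on fibers it is zero. So the fiber of $\gamma$ vanishes.

Step 3. Let $\tilde f_I^\varphi$ be obtained by applying $\varphi$ to the coefficients. Then $\tilde f_I^\varphi(x^p)\equiv\tilde f_I(x)^p\bmod p$. So, over $V_{pm}$, the map $x\mapsto x^p$ sends $T_I(\eps)$ to $\varphi^*T_I(\eps)$, compatibly with $I$ and $\eps$. Over $S$ it is the relative Frobenius. By (M1) and (M3) it induces the Frobenius of $\dR^{\FF}(X)$. By (P2), the Frobenius of $\mcE(X)$ is also induced by the relative Frobenius. The naturality in Proposition \ref{lift} thus shows that $\gamma$ commutes with Frobenius for large $m$. It then extends uniquely from $V_m\smallsetminus S$ to $\mcY\smallsetminus S$.

Finally, let $X'\to X$ be a map, and make the choices of Step 1 for both spaces. Cover $X'$ by the intersections of its opens with the preimages of those of $X$, and use the union of the two sets of coordinates. With thin enough tubes, the resulting diagram maps to both given diagrams. So $\gamma$ is natural in $X$ and independent of the choices.
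\end{proof}

\section{Crystalline cohomology over valued fields of characteristic $p$}\label{secfields}

\begin{assu}
We let $K$ be a perfectoid field of characteristic $p$, with an untilt $K^\sharp$ of characteristic $0$, and we take $S=\Spa(K,\mcO_K)$. Unless stated otherwise, $X$ is a smooth proper rigid analytic variety over $K$, and $h^{i,j}=\dim_KH^j(X,\Omega^i)$.
\end{assu}

The ring $W^\dagger(K)=\bigcup_m\mcO(V_m)$ of overconvergent Witt vectors is a discrete valuation ring, with uniformizer $p$ and completion $W(K)$. We let $H^n_\dagger(X)$ be the $n$-th cohomology group of the stalk of $\mcE(X)$ at $p=0$.

\begin{cor}\label{betti}
The $W^\dagger(K)$-module $H^n_\dagger(X)$ is finitely generated, and its completion is $H^n_{\crys}(X/W(K))$. Its rank is $b_n=\dim H^n_{\dR}(X,K^\sharp)$. If $t_n$ is the minimal number of generators of its torsion submodule, then
\[
b_n+t_n+t_{n+1}=\dim_KH^n_{\dR}(X/K)\le\sum_{i+j=n}h^{i,j}.
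\]
\end{cor}

\begin{proof}
The stalk is a perfect complex over a discrete valuation ring. So, for large $m$, the restriction of $\mcE(X)$ to $V_m$ is a finite sum of shifts of $\mcO$ and of sheaves $\mcO/p^a$. Theorem \ref{main} computes its completion and its fiber at $p=0$. By Theorem \ref{comparison}, the number of summands $\mcO[-n]$ is the rank of the vector bundle $\mathcal H^n(\dR^{\FF}(X))$, which is $b_n$ by \cite{LV}.
\end{proof}

Over a completed algebraic closure of $K$, this vector bundle is a sum of stable bundles $\mcO(-\lambda)$. The \emph{tilted Newton polygon} in degree $n$ is the convex polygon with these slopes $\lambda$, each counted with the rank of $\mcO(-\lambda)$. The \emph{Hodge polygon} has slope $i$ with multiplicity $h^{i,n-i}$.

\begin{thm}\label{newton}
In each degree $n$, the tilted Newton polygon lies on or above the Newton polygon of $H^n_{\crys}(X/W(K))[1/p]$, with the same endpoints. The latter lies on or above the Hodge polygon.
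\end{thm}

\begin{proof}
By Theorems \ref{main} and \ref{comparison}, the two Newton polygons are the special and the generic polygon of the $\varphi$-module $H^n_\dagger(X)[1/p]$. For any $\varphi$-module over $W^\dagger(K)[1/p]$, the special polygon lies on or above the generic one, with the same endpoints \cite[Proposition 5.5.1]{Ked05}.

For the second claim we adapt the theorem of Mazur and Ogus \cite[\S8]{BO}, using Nygaard's filtration \cite{Nyg}. For the gauge $M(X)$ put $\mathsf N^i=\varprojlim_a(N^i/p^a)[1/\pi]$. Then $\mathsf N^0=R\Gamma_{\crys}(X/W(K))$, and all the $\mathsf N^i$ are perfect over $W(K)$. The sum $\mathsf N=\bigoplus_{i\in\Z}\mathsf N^i$ is a graded complex over $\Lambda=W(K)[u,v]/(uv-p)$. Here $u\colon\mathsf N^{i+1}\to\mathsf N^i$ is the transition map, and $v\colon\mathsf N^i\to\mathsf N^{i+1}$ is multiplication by $p$. The map $u$ is invertible for $i<0$, and $v$ is invertible for $i\ge d$. So $\mathsf N$ has bounded, finitely generated cohomology. It therefore has a minimal graded free resolution $F$. The part of weight $i$ of $\mathsf N\otimes_\Lambda K$ is $R\Gamma(X,\Omega^i)[-i]$, so $F^n$ has $h^{i,n-i}$ generators of weight $i$.

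We have $\varphi_0=\varphi_dv^d$, and $\varphi_d$ is invertible here by Step 1 of Proposition \ref{functor}. A generator $e$ of weight $i$ contributes $u^ie$ to a basis in weight $0$, and $v^{d-i}e$ to a basis in weight $d$. Moreover $v^d(u^ie)=p^iv^{d-i}e$. Thus the $j$-th exterior power of $v^d$, from weight $0$ to weight $d$ in $F^n$, is divisible by $p^{h(j)}$, where $h(j)$ is the height of the Hodge polygon at $j$. This divisibility passes to the cocycles, which form saturated submodules, and then to cohomology modulo torsion. So the sum of the $j$ smallest slopes of Frobenius is at least $h(j)$.
\end{proof}

We end with Laurent series fields. Let $k$ be a perfect field of characteristic $p$, and let $K$ be the completed perfection of $k(\!(t)\!)$. Put $A_0=W(k)[\![t]\!]$, with $\varphi(t)=t^p$, and let $\Lambda_m$ be the $t$-adic completion of $A_0[p/t^m]$. The \emph{integral Robba ring} $\mcO^\dagger=\bigcup_m\Lambda_m[1/t]$ is a discrete valuation ring with uniformizer $p$. Its completion $\widehat\mcO$ is a Cohen ring of $k(\!(t)\!)$, and $t\mapsto[t]$ maps it to $W^\dagger(K)$.

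\begin{thm}\label{laurent}
Let $X$ be a smooth proper rigid analytic variety over $k(\!(t)\!)$. There are natural finitely generated $\mcO^\dagger$-modules $D^n(X)$, with a connection and a horizontal Frobenius whose linearization is invertible after inverting $p$, such that
\[
D^n(X)\otimes_{\mcO^\dagger}\widehat\mcO\cong H^n_{\crys}(X/\widehat\mcO),\qquad D^n(X)\otimes_{\mcO^\dagger}W^\dagger(K)\cong H^n_\dagger(X_K).
\]
\end{thm}

\begin{proof}
We replace $(A,\xi,\pi)$ by $(A_0,p,t)$ and $\mcO^+(V_m)$ by $\Lambda_m$. The results of Section \ref{secmodels}, from Lemma \ref{nak} to Proposition \ref{bounded}, do not use that the base is perfect, and they remain valid with integer exponents.

For a model $\mfB$ of $U$, let $E(\mfB)$ be its completed derived crystalline cohomology over $A_0$. It has a Frobenius. It also has a Gauss--Manin connection, which we view as an isomorphism between its pullbacks along the two maps $t\mapsto t$ and $t\mapsto t+t\eta$ to $A_0[\eta]/\eta^2$. By Proposition \ref{bounded}, $E(\mfB)/p$ is bounded and $(E(\mfB)/p)[1/t]=\Omega^\bullet(U)$.

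Take the stable category generated by these complexes with their two structures, and divide it by the objects that are negligible modulo $p$. As in Proposition \ref{MX}, we obtain an object $E(X)$ of the quotient with $(E(X)/p)[1/t]=R\Gamma_{\dR}(X)$. This complex is perfect by Kiehl's theorem \cite{Kie}. By Lemma \ref{nak}(1) and Corollary \ref{nearZ}(1), $E(X)\hot\Lambda_m$ is nearly perfect for large $m$, and it defines a perfect complex over $\mcO^\dagger$, functorial in $X$. Both structures pass to it, because $\varphi$ maps $\Lambda_m$ to $\Lambda_{pm}$ and $t\partial_t$ preserves $\Lambda_m$. We let $D^n(X)$ be its cohomology groups.

The first isomorphism is proved like Theorem \ref{main}(3). The map $k[\![t]\!][x]\to k[\![t]\!]\langle x\rangle$ is again relatively perfect, since $(t,x)$ is a $p$-basis of both rings. The second isomorphism comes from base change for models. In both cases we may pass to cohomology, because the extensions of $\mcO^\dagger$ are faithfully flat. For the same reason, the Frobenius is horizontal by the first isomorphism, and it is invertible after inverting $p$ by the second.
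\end{proof}

By the $p$-adic local monodromy theorem of Andr\'e, Kedlaya and Mebkhout (see \cite{Ked04}), $D^n(X)$ becomes quasi-unipotent over the Robba ring. Thus the crystalline cohomology of a smooth proper rigid analytic variety over $k(\!(t)\!)$ is potentially semistable, whether or not the variety is algebraic.

\end{document}
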